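\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\avg}{\operatorname{avg}}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=2em}

\title{Optimal packings and steep energies on the sphere}
\author{Claude}
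\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of the second term in the Tammes problem: the largest possible minimal distance among $N$ points on the unit sphere falls short of $(8\pi/(\sqrt3N))^{1/2}$ by an amount comparable to $N^{-5/6}$. More generally, on a closed manifold of dimension $2$, $8$ or $24$, the best packings by balls of diameter $\varepsilon$ lose a volume comparable to $\varepsilon^{2/3}\int|\Rm|^{1/3}$ against the Euclidean optimum. We show that these packings are close to a single lattice on most balls of radius $o(\varepsilon^{1/3})$, and we draw consequences for steep Riesz energies. Finally, we disprove the conjecture that every completely monotonic energy of five points on the sphere is minimized by the triangular bipyramid or by a square pyramid.
\end{abstract}

\maketitle

\section{Introduction and results}\label{sec:introduction}

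Let $\Sph$ be the unit sphere in $\R^3$. For $s>0$ and $N\geq2$, the minimal Riesz $s$-energy and the best packing distance are
$$
\mathcal E_s(N)=\min_{y_1,\ldots,y_N\in\Sph}\ \sum_{i<j}|y_i-y_j|^{-s},\qquad
d_N=\max_{y_1,\ldots,y_N\in\Sph}\ \min_{i<j}|y_i-y_j|.
$$
The case $s=1$ is the Thomson problem. Finding $d_N$ is the \emph{Tammes problem}, which arises in the limit $s\to\infty$.

Exact solutions are available only for a few small values of $N$. The Tammes problem has been solved for $N\leq14$ and $N=24$ (see \cite{MT,Rob}). Kryvonos, Liehr and Taylor \cite{KLT} recently found the eight-point minimizers for all Riesz exponents, starting from the optimal packing when $s$ is large. See \cite{T11} for further values of $N$ in the Thomson problem.

For large $N$, one expects the points to form a triangular lattice locally, and in the plane this lattice has now been shown to be universally optimal \cite{OAI}. The lattice does not fit on a curved surface. The basic questions are how much this costs and over what distances the lattice survives. A triangular lattice with $N$ points per area $4\pi$ has spacing
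$$
\lambda_N=\Bigl(\frac{8\pi}{\sqrt3\,N}\Bigr)^{1/2}.
$$
Habicht and van der Waerden \cite{HW} proved in 1951 that $d_N/\lambda_N\to1$. Table~\ref{tab:bounds} lists the classical estimates for the difference (see also \cite{SK}). Later constructions, such as those of Hamkins and Zeger \cite{HZ}, bound $\lambda_N-d_N$ from above. We know of no earlier lower bound of larger order than Fejes T\'oth's from 1943.

\begin{table}[htbp]
\centering
\small
\begin{tabular}{@{}lll@{}}
\toprule
Lower bound & Upper bound & References\\
\midrule
$cN^{-3/2}$ & & \cite{FT,Rob}\\
 & $CN^{-2/3}$ & \cite{HW}\\
$cN^{-5/6}$ & $CN^{-5/6}$ & Theorem~\ref{thm:tammes}\\
\bottomrule
\end{tabular}
\vspace{0.3cm}
\caption{Bounds for $\lambda_N-d_N$ when $N$ is large.}
\label{tab:bounds}
\end{table}

\subsection{The remainder in the Tammes problem}

Our first result gives the exact order.

\begin{theorem}\label{thm:tammes}
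There are constants $c,C>0$ such that, for all sufficiently large $N$,
$$
\lambda_N-CN^{-5/6}\leq d_N\leq\lambda_N-cN^{-5/6}.
$$
\end{theorem}

Thus an optimal packing has about $N^{2/3}$ fewer points than Fejes T\'oth's bound allows. For steep energies, the triangular lattice suggests the value $3N\lambda_N^{-s}$. The true value is larger by an exponential factor.

\begin{corollary}\label{cor:riesz}
There are constants $c,C,C_1>0$ such that, for large $N$ and all $s\geq C_1N^{1/3}\log N$,
$$
\exp\bigl(csN^{-1/3}\bigr)\leq\frac{\mathcal E_s(N)}{3N\lambda_N^{-s}}\leq\exp\bigl(CsN^{-1/3}\bigr),
$$
and every minimizer has minimal distance at least $\lambda_N-CN^{-5/6}$.
\end{corollary}

\subsection{Curved spaces of dimension 2, 8 and 24}

Theorem~\ref{thm:tammes} is a special case of a general law. For $d\in\{2,8,24\}$, let $\Lambda\subset\R^d$ be the triangular lattice, the $E_8$ lattice or the Leech lattice, scaled to have minimal distance $1$. Its covolume $\omega$ is $\sqrt3/2$, $2^{-4}$ or $2^{-24}$, respectively. These lattices solve the Euclidean packing problem, by Thue's theorem and by \cite{Via,CKMRV}.

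Let $M$ be a smooth closed Riemannian manifold of dimension $d$ with curvature tensor $\Rm$. An \emph{$\varepsilon$-packing} is a set $X\subset M$ whose points have mutual geodesic distances at least $\varepsilon$. Its \emph{deficit} is
$$
\mathcal D(X)=\frac{\vol(M)}{\omega\varepsilon^d}-\#X,
$$
and $\mathcal D_M(\varepsilon)$ denotes the smallest deficit of an $\varepsilon$-packing.

\begin{theorem}\label{thm:main}
For $d\in\{2,8,24\}$ there are constants $c,C>0$ such that every smooth closed Riemannian manifold $M$ of dimension $d$ satisfies
$$
c\int_M|\Rm|^{1/3}\leq\liminf_{\varepsilon\downarrow0}\varepsilon^{d-2/3}\mathcal D_M(\varepsilon)
\leq\limsup_{\varepsilon\downarrow0}\varepsilon^{d-2/3}\mathcal D_M(\varepsilon)\leq C\int_M|\Rm|^{1/3}.
$$
\end{theorem}

In particular, this gives the order of the second term for spherical codes of small minimal angle in $\R^3$, $\R^9$ and $\R^{25}$. The proof shows that, where the curvature is nonzero, each ball of radius comparable to $\varepsilon^{1/3}$ carries as much distortion as a grain boundary running across it. Below this scale, an optimal packing is a single crystal in most places.

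\begin{theorem}\label{thm:grains}
Let $M$ be as in Theorem~\ref{thm:main}, and let $X_\varepsilon$ be $\varepsilon$-packings with $\mathcal D(X_\varepsilon)\leq O(\varepsilon^{2/3-d})$ as $\varepsilon\downarrow0$. Let $\delta>0$, and let $r=r(\varepsilon)$ satisfy $r/\varepsilon\to\infty$ and $r/\varepsilon^{1/3}\to0$. Then the following holds for all $z\in M$ outside a set of volume $o(1)$. In normal coordinates at $z$, there is a congruent copy of $\varepsilon\Lambda$ such that all but a fraction $\delta$ of the points of $X_\varepsilon\cap B(z,r)$ lie within distance $\delta\varepsilon$ of it.
\end{theorem}

On $\Sph$, the theorem applies to the solutions of the Tammes problem and to the minimizers in Corollary~\ref{cor:riesz}. It gives positional order over $o(N^{1/3})$ lattice spacings.

We do not prove that the limit in Theorem~\ref{thm:main} exists, and our constant $c$ is not explicit. The argument does not cover $d=3$, where the densest packing is not unique.

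\subsection{Completely monotonic potentials}

A smooth function $v$ is \emph{completely monotonic} if $(-1)^kv^{(k)}\geq0$ for all $k\geq0$. For $Y=(y_1,\ldots,y_N)$, put $E_v(Y)=\sum_{i<j}v(|y_i-y_j|^2)$. Cohn and Woo \cite{CW} proposed short lists of configurations that should contain a minimizer for every such $v$, for eight points on $\Sph$ and for ten points on $\mathbb S^3$. Both proposals are refuted in \cite{KLT}, the second by an example of Cohn.

An older conjecture of this kind is due to Ballinger, Blekherman, Cohn, Giansiracusa, Kelly and Sch\"urmann \cite{BBC} and is restated in \cite{Coh}. It asserts that for five points on $\Sph$, either the triangular bipyramid or a square pyramid is always a minimizer. This fails as well.

\begin{theorem}\label{thm:five}
Let $v(r)=\exp(30(1-r/2))+\exp(10^6(1-r/2))$. There is a configuration of five points on $\Sph$ whose energy $E_v$ is smaller than that of the triangular bipyramid and of every square pyramid.
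\end{theorem}

\section{Notation and proof strategy}\label{sec:strategy}

\subsection{Notation}

We write $B_r$ for the ball of radius $r$ about the origin of $\R^d$. The constants $c,C>0$ depend only on $d$ and on any indicated parameters. Constants in $O(\cdot)$ may also depend on $M$, and $\varepsilon$ is always small in terms of $M$. A packing is \emph{saturated} if no point can be added to it. Every packing is contained in a saturated one.

Let $\Lambda^*$ be the dual lattice and let $\T=\R^d/\Lambda$. The characters of $\T$ are $\chi_\xi(p)=\exp(2\pi i\,\xi\cdot p)$ with $\xi\in\Lambda^*$. For an algebraic curvature tensor $R$, define the matrix field
$$
q_R(x)_{ij}=-\frac13\sum_{k,l}R_{ikjl}x_kx_l.
$$
In normal coordinates at $z$, the metric of $M$ is $I+q_{\Rm(z)}(x)+O(|x|^3)$.

We use the following facts about $\Lambda$ (see \cite{CS}). Its covering radius is at most $1/\sqrt2$. Its minimal vectors generate it, and a quadratic form that vanishes on all of them is zero. For every minimal vector $w$, the minimal vectors $v$ with $v\cdot w=1/2$ span $\R^d$. Finally, in their usual scaling, $E_8$ is the only even unimodular lattice in $\R^8$, and the Leech lattice is the only one in $\R^{24}$ without vectors of squared length $2$.

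\subsection{Proof strategy}

A lattice patch of diameter $\ell$ loses a fraction $|\Rm|\ell^2$ of its points through distortion and a fraction $\varepsilon/\ell$ at its boundary. Balancing the two losses gives the upper bound in Theorem~\ref{thm:main} (Section~\ref{sec:construction}). This is a patching construction in the tradition of \cite{HW,HZ}. The main task is to show that no arrangement of defects does better.

In Section~\ref{sec:stability}, we show that the deficit controls the sum of the local distances from $X$ to the lattice. For $d=2$ we use the truncated Voronoi cells from a well-known proof of Thue's theorem (see \cite{Hal}). For $d=8,24$ we localize the uniqueness argument of Cohn and Elkies \cite{CE}. Euclidean stability in these two dimensions was established by B\"or\"oczky, Radchenko and Ramos \cite{BRR}. What we need is an estimate on a curved space that is linear in the deficit.

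In Section~\ref{sec:rigidity}, a packing is represented by a map $\varphi$ into $\T$, which records the position relative to the local lattice. Such a map makes sense even in the presence of dislocations. We compare $\varphi$ with its own translates, using the classical fact that the difference of two solutions of an eikonal equation solves a transport equation. The $H$-measures of Tartar \cite{Tar} and G\'erard \cite{Ger} then show that the increments of $\varphi$ are compact. The symmetry of second differences forces the curvature to vanish. Section~\ref{sec:proofs} assembles these results, and Section~\ref{sec:five} contains the proof of Theorem~\ref{thm:five}.

\section{A construction of dense packings}\label{sec:construction}

\begin{proposition}\label{prop:upper}
We have $\limsup_{\varepsilon\downarrow0}\varepsilon^{d-2/3}\mathcal D_M(\varepsilon)\leq C\int_M|\Rm|^{1/3}$.
\end{proposition}

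\begin{proof}
Fix $\tau>0$ and a smooth triangulation of $M$ whose simplices $U_j$ lie in $2$-bi-Lipschitz charts. Put $\kappa_j=\tau+\sup_{U_j}|\Rm|$ and $\ell_j=(\varepsilon/\kappa_j)^{1/3}$. Cut $U_j$ into pieces $Q$ by the coordinate grid of mesh $\ell_j$. Let $Q'$ consist of the points of $Q$ at distance at least $\varepsilon$ from $M\setminus Q$. The sets $Q\setminus Q'$ in $U_j$ have total volume at most $C\varepsilon\vol(U_j)/\ell_j+O(\varepsilon)$.

Normal coordinates at a point of $Q$ distort distances and volumes in $Q$ by a factor of at most $1+C\kappa_j\ell_j^2$. In these coordinates, intersect $Q'$ with a random translate of $(1+C\kappa_j\ell_j^2)\varepsilon\Lambda$. The result is an $\varepsilon$-packing whose expected size is at least $(1-C'\kappa_j\ell_j^2)\vol(Q')/(\omega\varepsilon^d)$. The union over all pieces is again an $\varepsilon$-packing. Since $\kappa_j\ell_j^2=\varepsilon/\ell_j=\kappa_j^{1/3}\varepsilon^{2/3}$, we obtain
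$$
\mathcal D_M(\varepsilon)\leq C\varepsilon^{2/3-d}\sum_j\kappa_j^{1/3}\vol(U_j)+O(\varepsilon^{1-d}).
$$
Let $\varepsilon\downarrow0$, and then refine the triangulation and let $\tau\downarrow0$.
\end{proof}

\section{Linear stability of the lattice}\label{sec:stability}

In this section, $X$ is a saturated $\varepsilon$-packing and $\varepsilon$ is the unit of length. Thus $M$ has volume $O(\varepsilon^{-d})$ and curvature $O(\varepsilon^2)$. For $x\in X$ and $r\geq1$, define
$$
D_r(x)=\min_F\ \max_{p\in\Lambda,\,|p|\leq r}\dist\bigl(\exp_x(Fp),X\bigr),\qquad e(x)=D_5(x),
$$
where $F$ runs over the linear isometries $\R^d\to T_xM$. By saturation, $D_r\leq1$. If $D_r(x)$ is small, then every point of $X\cap B(x,r-1)$ is one of the points that approximate the lattice, because the covering radius of $\Lambda$ is less than $1$.

Suppose that $x,y\in X$ have distance at most $3$ and that $e(x)$ and $e(y)$ are small. Both of the associated copies of $\Lambda$ approximate $y$ and its nearest neighbors. Hence they agree near $x$ up to $C(e(x)+e(y))+O(\varepsilon^2)$. Applying this along chains of points gives
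\begin{equation}\label{eq:chain}
D_r(x)\leq C_r\max_{y\in X\cap B(x,2r)}e(y)+O(\varepsilon^2).
\end{equation}

\begin{proposition}\label{prop:stability}
We have $\sum_{x\in X}e(x)\leq C\mathcal D(X)+O(\varepsilon^{1-d})$.
\end{proposition}

\subsection{Dimension 2}

\begin{proof}[Proof of Proposition~\ref{prop:stability} for $d=2$]
First consider a planar $1$-packing that contains the origin, and intersect the Voronoi cell of the origin with the disc of radius $1/\sqrt3$. A point at distance $\lambda_i<2/\sqrt3$ cuts from this disc a circular segment of angle $\alpha_i=2\arccos(\lambda_i\sqrt3/2)\leq\pi/3$. These segments do not overlap, since no open disc of radius $1/\sqrt3$ contains three points of the packing. With $\beta=3\sqrt3/(2\pi)<1$, the truncated cell therefore has area $\omega+t$, where
$$
6t=(1-\beta)\Bigl(2\pi-\sum_i\alpha_i\Bigr)+\sum_i(\sin\alpha_i-\beta\alpha_i).
$$
By concavity, $\sin\alpha-\beta\alpha\geq c\min(\alpha,\pi/3-\alpha)$ on $[0,\pi/3]$. Hence $t\geq0$. If $t$ is small, then exactly six of the angles are within $Ct$ of $\pi/3$. The six corresponding arcs do not overlap, so their points are within $Ct$ of the vertices of a regular hexagon of radius $1$ about the origin.

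Apply this to $X\cap B(x,3)$ in normal coordinates at $x$, after a dilation by $1+O(\varepsilon^2)$. The Voronoi cell $V(x)\subset M$ then satisfies
$$
D_1(x)\leq C\bigl(\vol V(x)-\omega\bigr)+O(\varepsilon^2).
$$
The hexagons of neighboring points share two triangles. Thus \eqref{eq:chain} also holds with $D_1$ in place of $e$. Summing over $x$ proves the claim, since $\sum_x(\vol V(x)-\omega)=\omega\mathcal D(X)$.
\end{proof}

\subsection{Dimensions 8 and 24}

A \emph{flex} of a subset of $\Lambda$ is a map $u$ from this subset to $\R^d$ such that $(p-p')\cdot(u(p)-u(p'))=0$ whenever $|p-p'|=1$. It is \emph{trivial} if $u(p)=Wp+b$ with a skew-symmetric matrix $W$.

\begin{lemma}\label{lem:flex}
There is $r_0\geq5$ such that every flex of $\Lambda\cap\overline B_{r_0}$ is trivial on $\Lambda\cap\overline B_5$.
\end{lemma}

\begin{proof}
Let $u$ be a flex of all of $\Lambda$, and let $v,w$ be minimal vectors with $v\cdot w=1/2$. On each coset of the triangular lattice $\Z v+\Z w$, the component of $u$ in the plane of $v$ and $w$ is a planar flex, and so it is affine. Hence the second difference of $v\cdot u$ in the direction $w$ vanishes. These vectors $v$ span $\R^d$, so the same holds for $u$. Since the vectors $w$ generate $\Lambda$, the map $u$ is a polynomial. The flex condition now gives $v\cdot(\nabla u)v=0$ for all minimal vectors $v$. Therefore $\nabla u$ is skew-symmetric and $u$ is trivial.

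For fixed $r$, the spaces of flexes of $\Lambda\cap\overline B_r$ that extend to $\Lambda\cap\overline B_{r'}$ decrease with $r'$. They have finite dimension, so they are eventually equal to a space $\mathcal F_r$. The restriction maps between the spaces $\mathcal F_r$ are onto. Thus every element of $\mathcal F_5$ extends to $\Lambda$ and is trivial.
\end{proof}

Put $m=1$ for $d=8$ and $m=2$ for $d=24$, so that $\sqrt{2m}\,\Lambda$ is even and unimodular. By \cite{Via,CKMRV}, there is a radial Schwartz function $f$ on $\R^d$ with
$$
f(0)=1,\qquad\widehat f(0)=\omega,\qquad\widehat f\geq0,\qquad f(r)\leq0\quad\text{for }r\geq1,
$$
whose zeros $r\geq1$ are exactly those with $mr^2\in\Z$. The zero at $r=1$ is simple, as one sees by differentiating the Poisson summation formula for $t\Lambda$ at $t=1$. Hence $-f(r)\geq c(r-1)$ on $[1,1.1]$.

\begin{proof}[Proof of Proposition~\ref{prop:stability} for $d=8,24$]
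For $x\in X$, put
$$
\sigma(x)=-\sum_{y\in X\setminus\{x\}}f(\dist(x,y))\geq0.
$$
Fix a nonzero Schwartz function $g\geq0$ such that $\widehat g$ is supported in $B_1$ and $|\widehat g|^2\leq\widehat f$.

\smallskip
\textbf{Step 1.} We transfer the linear programming bound to $M$. Choose functions $\psi_j\geq0$ with $\sum_j\psi_j^2=1$ and $|\nabla\psi_j|\leq C\varepsilon^{1/2}$, supported in balls of radius $\varepsilon^{-1/2}$ of bounded overlap. Let $|x-y|_j$ be the Euclidean distance in normal coordinates on the $j$th ball. Then $|x-y|_j=(1+O(\varepsilon))\dist(x,y)$, and
$$
\sum_j\psi_j(x)\psi_j(y)=1-\frac12\sum_j\bigl(\psi_j(x)-\psi_j(y)\bigr)^2=1+O\bigl(\varepsilon\dist(x,y)^2\bigr).
$$
It follows that
$$
\sum_j\psi_j(x)\psi_j(y)f(|x-y|_j)=f(\dist(x,y))+O\bigl(\varepsilon(1+\dist(x,y))^{-d-1}\bigr).
$$
Integrate this in both variables against the signed measure $\nu=\sum_{x\in X}\delta_x-\omega^{-1}\vol$. On the left we use $\widehat f\geq|\widehat g|^2$ in each chart. On the right we use $\int_Mf(\dist(x,y))\,dy=\omega+O(\varepsilon)$. The result is
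\begin{equation}\label{eq:lp}
\sum_{x\in X}\sigma(x)+\sum_j\int_{\R^d}|g*(\psi_j\nu)|^2\leq\mathcal D(X)+O(\varepsilon^{1-d}).
\end{equation}

\smallskip
\textbf{Step 2.} Fix a small $\delta>0$, and call $x\in X$ \emph{regular} if $D_{r_0}(x)\leq\delta$. We show that at most $C_\delta\mathcal D(X)+O(\varepsilon^{1-d})$ points are irregular. For each $x$, choose $j$ with $\psi_j(x)\geq c$. By \eqref{eq:lp}, it suffices to find $k=k(d,\delta)$ such that, for small $\varepsilon$, every irregular point satisfies
$$
\sum_{y\in X\cap B(x,k)}\sigma(y)+\int_{B(x,k)}|g*(\psi_j\nu)|^2\geq\frac1k.
$$

If there is no such $k$, take counterexamples with $k\to\infty$, and with $\varepsilon$ so small that the metrics become Euclidean in the limit. Centered at $x$, a subsequence converges locally to a $1$-packing $X_\infty\ni0$ of $\R^d$. All its squared distances lie in $m^{-1}\Z$, and
\begin{equation}\label{eq:limit-density}
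\sum_{y\in X_\infty}g(\,\cdot-y)=\widehat g(0)/\omega.
\end{equation}
In particular, $X_\infty$ has density $1/\omega$. It generates a lattice $\Gamma$ for which $\sqrt{2m}\,\Gamma$ is even. The covolume of $\Gamma$ is therefore at least $\omega$. Since $X_\infty\subseteq\Gamma$, it equals $\omega$, and $\sqrt{2m}\,\Gamma$ is unimodular.

The nonzero vectors of $\Gamma^*=2m\Gamma$ have length at least $2$. By Poisson summation, \eqref{eq:limit-density} also holds with $\Gamma$ in place of $X_\infty$. As $g\geq0$, this forces $X_\infty=\Gamma$. Hence $\Gamma$ has minimal distance at least $1$ and is congruent to $\Lambda$. This contradicts the irregularity of $x$.

\smallskip
\textbf{Step 3.} Let $x$ be regular. In suitable normal coordinates, the nearby points of $X$ are $p+u(p)$ with $p\in\Lambda\cap\overline B_{r_0}$ and $|u|\leq D_{r_0}(x)+O(\varepsilon^2)$. If $|p-p'|=1$, the corresponding points $y,y'\in X$ satisfy
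$$
|(p-p')\cdot(u(p)-u(p'))|\leq\dist(y,y')-1+CD_{r_0}(x)^2+O(\varepsilon^2),
$$
and $\dist(y,y')-1\leq C\sigma(y)$. By Lemma~\ref{lem:flex} and linear algebra, the distance of $u$ on $\Lambda\cap\overline B_5$ from a trivial flex is at most $C$ times the largest of the left-hand sides. This trivial flex has size at most $C\max|u|$, so it differs from the displacement of a rigid motion by at most $C\max|u|^2$. Using $D_{r_0}(x)\leq\delta$ and \eqref{eq:chain}, we get
$$
e(x)\leq C\sum_{y\in X\cap B(x,2r_0)}\bigl(\sigma(y)+\delta e(y)\bigr)+O(\varepsilon^2).
$$
Sum this over the regular points, and use $e\leq1$ and Step 2 for the others. If $\delta$ is small in terms of $d$, the term $C\delta\sum_ye(y)$ can be absorbed on the left. The claim follows from \eqref{eq:lp}.
\end{proof}

\section{Rigidity of maps into the torus}\label{sec:rigidity}

The maps in the following definition are, up to small jumps, almost isometric after division by $L_n$.

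\begin{definition}\label{def:admissible}
Let $q$ be a symmetric matrix field whose entries are polynomials of degree at most two, and let $L_n>0$. Suppose that $\varphi_n:B_r\to\T$ is affine on each cell of a finite polyhedral partition, and write its gradient on the cells as $L_nA_n$. The sequence $(\varphi_n)$ is \emph{$q$-admissible} on $B_r$ if the following hold.
\begin{enumerate}
\item The fields $A_n$ and $Q_n=L_n(A_nA_n^T-I)$ are uniformly bounded and converge in $L^1(B_r)$ to $I$ and $q$, respectively.
\item Let $J_n$ be surface measure on the interfaces, weighted by the sum of the sizes of the jumps of $\varphi_n$ (measured in $\T$) and of $A_n$. Then $J_n(B_r)\to0$.
\end{enumerate}
\end{definition}

The goal of this section is the following statement.

\begin{proposition}\label{prop:rigidity}
Let $(\varphi_n)$ be $q_R$-admissible on $B_{11}$, with $L_n\to\infty$. Then $R=0$. Moreover, along a subsequence there are orthogonal matrices $O_n$ and points $p_n\in\T$ such that $\varphi_n(x)-L_nO_nx-p_n\to0$ in measure on $B_{1/2}$.
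\end{proposition}

\subsection{Compactness of the increments}

A measurable function on a convex open set is \emph{invariant along} $\xi$ if it agrees almost everywhere with each of its translates in the direction $\xi$, where both are defined. A function that is invariant along two vectors is invariant along their span.

\begin{lemma}\label{lem:killing}
Let $B$ be a ball and let $g:B\to\T$ be measurable. Suppose that $\chi_\xi(g)$ is invariant along $\xi$ for every $\xi\in\Lambda^*$. Then $g(x)=Wx+p$ almost everywhere, with a skew-symmetric matrix $W$.
\end{lemma}

\begin{proof}
Fix $v\in\Lambda^*\setminus\{0\}$ and $t\in\R$, and put $G=g(\,\cdot+tv)-g$. Then $\chi_v(G)=1$. Hence $\chi_\xi(G)=\chi_{\xi+v}(G)$ is invariant along both $\xi$ and $\xi+v$, and so along $v$. Thus all second differences of $g$ in the direction $v$ vanish. Measurable solutions of Cauchy's equation are linear, so $g$ is affine on almost every line in this direction:
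$$
g(x+tv)=g(x)+t\,b_v(x),\qquad b_v(x)\in\R^d.
$$
As $t$ is arbitrary, the real function $\xi\cdot b_v$ is invariant along $\xi$ for every $\xi\in\Lambda^*$. The same argument shows that $b_v$ is affine on almost every line in each direction of a basis of $\Lambda^*$. Hence $b_v$ is a polynomial. It follows that $g$ is locally Lipschitz and lifts to $\R^d$. The hypothesis now says that $\nabla g$ is skew-symmetric, which implies that $\nabla g$ is constant.
\end{proof}

Fix a basis of $\Lambda^*$, and let $S\subset\Lambda^*$ consist of the vectors whose coordinates lie in $\{1,\ldots,50\}$. An affine hyperplane contains at most a fraction $1/50$ of $S$.

\begin{lemma}\label{lem:compact}
Let $(\varphi_n)$ be $q$-admissible on $B_{10}$. Let $|w_n|\leq1$ and $w_n\to w$, and put $h_n=\varphi_n(\,\cdot+w_n)-\varphi_n$. Suppose that
\begin{equation}\label{eq:coherent}
\sum_{\zeta\in S}\bigl(1-|\avg_{B_1}\chi_\zeta(h_n)|\bigr)\leq\frac14.
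\end{equation}
Then a subsequence of $h_n$ converges in measure on $B_9$, modulo $\Lambda$, to a polynomial map $h$ of degree at most two with $\nabla h+\nabla h^T=q(\,\cdot+w)-q$.
\end{lemma}

\begin{proof}
The field $\Sigma=q(\,\cdot+w)-q$ is affine. Hence there is a quadratic map $P$ with $\nabla P+\nabla P^T=\Sigma$. Its second derivatives are
\begin{equation}\label{eq:christoffel}
\partial_j\partial_kP_i=\tfrac12(\partial_j\Sigma_{ik}+\partial_k\Sigma_{ij}-\partial_i\Sigma_{jk}).
\end{equation}
Passing to a subsequence, assume that $H_\xi^n=\chi_\xi(h_n)$ converges weakly to $m_\xi$ for every $\xi\in\Lambda^*$. For almost every $x$, the numbers $m_\xi(x)$ are the Fourier coefficients of a probability measure on $\T$, the Young measure of $h_n$. Let $E$ be the set where this measure is a point mass. For any basis $\xi_1,\ldots,\xi_d$ of $\Lambda^*$, it is the set where $|m_{\xi_1}|=\dots=|m_{\xi_d}|=1$.

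\smallskip
\textbf{Step 1.} We derive a transport equation. Put $a=A_n^T\xi$, $a'=a(\,\cdot+w_n)$ and $b_n=(a+a')/2$. Away from the interfaces, $\nabla H_\xi^n=2\pi iL_n(a'-a)H_\xi^n$. Since $2b_n\cdot(a'-a)=|a'|^2-|a|^2$, we have
\begin{equation}\label{eq:transport}
\dv(b_nH_\xi^n)=\pi i\,\bigl(\xi\cdot(Q_n(\,\cdot+w_n)-Q_n)\xi\bigr)H_\xi^n+\nu_n,
\end{equation}
where the measure $\nu_n$ has total variation at most $C_\xi J_n(B_{10})$. As $b_n\to\xi$ in $L^2$, the limit equation is $\xi\cdot\nabla m_\xi=\pi i(\xi\cdot\Sigma\xi)m_\xi$. Therefore
\begin{equation}\label{eq:invariant}
m_\xi\,\chi_\xi(-P)\ \text{ is invariant along }\xi.
\end{equation}

By \eqref{eq:transport}, $\xi\cdot\nabla H_\xi^n$ is the sum of a bounded sequence of measures and of $\dv((\xi-b_n)H^n_\xi)$, which tends to zero in $H^{-1}$. It is also bounded in $W^{-1,\infty}$. Murat's lemma \cite{Mur} states that such a sequence is precompact in $H^{-1}_{\mathrm{loc}}$.

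\smallskip
\textbf{Step 2.} We show that $E$ has positive measure. We use the existence theorem and the localization principle for $H$-measures \cite{Tar,Ger}, applied to the bounded sequences $H_\xi^n-m_\xi$. Along a subsequence, they give for almost every $x$ a positive semidefinite Hermitian matrix of measures $\mu_{\xi,\zeta}$ on the unit sphere $\mathbb S^{d-1}$ with
$$
\mu_{\xi,\zeta}(\mathbb S^{d-1})=m_{\xi-\zeta}(x)-m_\xi(x)\overline{m_\zeta(x)}.
$$
By the precompactness in Step 1, $\mu_{\zeta,\zeta}$ is concentrated on $\zeta^\perp$.

Fix such an $x$. Put $V(\xi)=1-|m_\xi|^2$ and $V^*=\sup_\xi V(\xi)\leq1$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:covariance}
|m_{\xi-\zeta}-m_\xi\overline{m_\zeta}|^2\leq\mu_{\xi,\xi}(\zeta^\perp)\,V^*.
\end{equation}
Let $\xi\in\Lambda^*$. Averaging over $S$, we find $\zeta\in S$ such that
$$
\mu_{\xi,\xi}(\zeta^\perp)+\mu_{\xi,\xi}\bigl((\xi+\zeta)^\perp\bigr)\leq\frac2{50}V(\xi).
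$$
Applying \eqref{eq:covariance} to the pairs $(\xi,-\zeta)$ and $(\xi,\xi+\zeta)$ yields
$$
|m_{\xi+\zeta}-m_\xi m_\zeta|\leq V^*/5,\qquad|m_\zeta-\overline{m_\xi}\,m_{\xi+\zeta}|\leq V^*/5.
$$
Hence $|m_\zeta|V(\xi)\leq2V^*/5$. By \eqref{eq:coherent}, on a set of positive measure we have $|m_\zeta|\geq1/2$ for all $\zeta\in S$. There we obtain $V^*\leq4V^*/5$, that is, $V^*=0$.

\smallskip
\textbf{Step 3.} We show that $E$ has full measure. Given $v\in\R^d$, there are bases $\xi_1,\ldots,\xi_d$ of $\Lambda^*$ and real numbers $t_j$ for which all $t_j\xi_j$ are arbitrarily close to $v$. To see this, take a primitive vector $\xi_1$ nearly parallel to $v$, complete it to a basis, and add a large multiple of $\xi_1$ to the other vectors.

By \eqref{eq:invariant}, $|m_{\xi_j}|$ is invariant along $\xi_j$. Hence $\mathbf1_E(x)\geq\prod_j\mathbf1_E(x+t_j\xi_j)$ for almost every $x\in B_9$. Translations are continuous in $L^1$, so $\mathbf1_E(x)\geq\mathbf1_E(x+v)$ almost everywhere on $B_9$. Since $v$ is arbitrary, $E$ has full measure.

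Thus $m_\xi=\chi_\xi(h)$ for a measurable map $h$, and $h_n\to h$ in measure. By \eqref{eq:invariant}, Lemma~\ref{lem:killing} applies to $h-P$, which completes the proof.
\end{proof}

\subsection{Second differences and curvature}

\begin{proof}[Proof of Proposition~\ref{prop:rigidity}]
We pass to subsequences without comment.

\smallskip
\textbf{Step 1.} We choose a scale at which \eqref{eq:coherent} holds. The measure $\vartheta_n=J_n+(|A_n-I|+|Q_n-q_R|)\,dx$ has total mass $o(1)$. By the Hardy--Littlewood maximal inequality, there are points $x_n\to0$, each in the interior of a cell, such that
$$
\sup_{0<\rho\leq1}\rho^{-d}\vartheta_n(B(x_n,10\rho))\to0.
$$
For $0<\rho\leq1$, put
$$
\Omega_n(\rho)=\max_{|w|\leq\rho}\ \sum_{\zeta\in S}\Bigl(1-\bigl|\avg_{B(x_n,\rho)}\chi_\zeta\bigl(\varphi_n(\,\cdot+w)-\varphi_n\bigr)\bigr|\Bigr).
$$
This function is continuous and vanishes for small $\rho$. Let $\rho_n$ be the largest $\rho\leq1$ with $\Omega_n(\rho)\leq1/4$, and assume that $\rho_n\to\rho_\infty\in[0,1]$.

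By the choice of $x_n$, the maps $\widetilde\varphi_n(x)=\varphi_n(x_n+\rho_nx)$ are $q$-admissible on $B_{10}$ for $q=\rho_\infty^3q_R$, with $\rho_nL_n$ in place of $L_n$. Lemma~\ref{lem:compact} applies to them for every convergent sequence $w_n$ in $\overline B_1$. We write $h^v$ for the limit that belongs to the constant sequence $w_n=v$.

\smallskip
\textbf{Step 2.} We show that $q=0$. Let $h$ be the limit that belongs to $w_n\to w$. The second difference of $\widetilde\varphi_n$ in the directions $w_n$ and $v$ can be computed in either order. Hence
\begin{equation}\label{eq:symmetry}
h(x+v)-h(x)\equiv h^v(x+w)-h^v(x)\pmod\Lambda,\qquad x\in B_8.
\end{equation}
Put $\Gamma_{ijk}=\frac12(\partial_jq_{ik}+\partial_kq_{ij}-\partial_iq_{jk})$, and let $e_1,\ldots,e_d$ be the standard basis. By \eqref{eq:christoffel}, $\partial_j\partial_kh_i^{e_a}=\partial_a\Gamma_{ijk}$. Take $w_n=e_a$ and $v=e_b$ in \eqref{eq:symmetry} and differentiate in $x_k$. This gives
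$$
\partial_a\Gamma_{ibk}-\partial_b\Gamma_{iak}=0.
$$
The left-hand side is the curvature tensor of the metric $I+q$ at the origin. Therefore $\rho_\infty^3R=0$ and $q=0$.

\smallskip
\textbf{Step 3.} We show that every limit $h$ is constant. By Step 2, the gradients $W$ of $h$ and $W(v)$ of $h^v$ are constant and skew-symmetric. By \eqref{eq:symmetry}, $Wv-W(v)w\in\Lambda$. For an integer $k\geq1$, the map $h^v$ is a sum of $k$ translates of $h^{v/k}$, so $W(v/k)=W(v)/k$. Replacing $v$ by $v/k$ with $k$ large, we find that $Wv=W(v)w$.

In particular, the tensor $e_i\cdot W(e_j)e_k$ is symmetric in $j,k$ and antisymmetric in $i,k$. Such a tensor is zero. Hence $We_j=W(e_j)w=0$ for all $j$, as claimed.

Since the sequence $w_n$ was arbitrary, $\Omega_n(\rho_n)\to0$. But $\Omega_n(\rho_n)=1/4$ whenever $\rho_n<1$. Thus $\rho_n=1$ for large $n$, and Step 2 gives $R=0$.

\smallskip
\textbf{Step 4.} We approximate $\widetilde\varphi_n=\varphi_n(x_n+\cdot\,)$ by an affine map. Fix $\xi\in\Lambda^*$. Put $F_n=\chi_\xi(\widetilde\varphi_n)$ and $c_n(w)=\avg_{B_1}F_n(\,\cdot+w)\overline{F_n}$. By Step 3,
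\begin{equation}\label{eq:eigen}
\sup_{|w|\leq1}\ \int_{B_9}\bigl|F_n(x+w)\overline{F_n(x)}-c_n(w)\bigr|\,dx\to0.
\end{equation}
Hence $|c_n|\to1$ and $c_n(w+w')-c_n(w)c_n(w')\to0$, uniformly for $w,w',w+w'\in\overline B_1$. The continuous argument $\theta_n$ of $c_n$ with $\theta_n(0)=0$ is therefore additive up to an error $t_n\to0$.

By the following standard argument, $\theta_n$ is within $Ct_n$ of a linear function. Subtract a linear function so that $\theta_n(e_j)=0$ for all $j$. Let $K$ be the maximum of $|\theta_n(te_j)|$ over $0\leq t\leq1$. Replacing $t$ by $1-t$ if necessary, we find $t\leq1/2$ with $|\theta_n(te_j)|\geq K-t_n$. Doubling $t$ gives $2(K-t_n)\leq K+t_n$, so $K\leq3t_n$. Approximate additivity extends the bound from these segments to $\overline B_1$.

Thus $c_n(w)=\exp(2\pi ik_n\cdot w)+o(1)$ for some $k_n\in\R^d$. Integrate \eqref{eq:eigen} over $w$ and fix a suitable $x\in B_{1/2}$. It follows that $G_n=F_n\exp(-2\pi ik_n\cdot x)$ is within $o(1)$ of a constant of modulus one in $L^1(B_{1/2})$. Doing this for a basis of $\Lambda^*$, we obtain matrices $T_n$ and points $p_n\in\T$ such that $\widetilde\varphi_n(x)-T_nx-p_n\to0$ in measure on $B_{1/2}$. For every $\xi\in\Lambda^*$ we may then take $k_n=T_n^T\xi$.

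\smallskip
\textbf{Step 5.} It remains to identify $T_n$. With $a=A_n^T\xi$, the computation that gave \eqref{eq:transport} shows that
$$
\dv\bigl((a+k_n/L_n)G_n\bigr)=2\pi i\bigl(L_n|\xi|^2-|k_n|^2/L_n+\xi\cdot Q_n\xi\bigr)G_n,
$$
up to a measure of total variation $o(1+|k_n|/L_n)$. Test this against a fixed bump function in $B_{1/2}$. Since $a\to\xi$, $Q_n\to0$ and $G_n$ is asymptotically constant, we get
$$
\bigl(L_n|\xi|-|k_n|\bigr)\bigl(|\xi|+|k_n|/L_n\bigr)=o\bigl(1+|k_n|/L_n\bigr).
$$
Hence $|T_n^T\xi|=L_n|\xi|+o(1)$ for every $\xi\in\Lambda^*$. This gives $T_nT_n^T=L_n^2I+o(L_n)$, and so $T_n=L_nO_n+o(1)$ with $O_n$ orthogonal. Since $x_n\to0$, the conclusion passes from $\widetilde\varphi_n$ to $\varphi_n$ after a change of $p_n$.
\end{proof}

\section{Proofs of the packing theorems}\label{sec:proofs}

\subsection{From packings to maps}

Consider manifolds $M_n$ with saturated $\varepsilon_n$-packings $X_n$, points $z_n\in M_n$ and lengths $\ell_n$ such that $L_n=\ell_n/\varepsilon_n\to\infty$. We use normal coordinates at $z_n$ with $\ell_n$ as the unit of length, and we write $\gamma_n$ for the metric in these coordinates. We assume that the coordinates are defined on $B_{20}$ and that
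\begin{equation}\label{eq:chart}
L_n(\gamma_n-I)\to q_R\quad\text{in }C^1(B_{20}),\qquad\sum_{x\in X_n\cap B_{12}}e(x)=o(L_n^{d-1}).
\end{equation}

\begin{proposition}\label{prop:local}
Under these assumptions, $R=0$. Moreover, along a subsequence, all but $o(L_n^d)$ points of $X_n\cap B_{1/2}$ lie within distance $o(1/L_n)$ of a congruent copy of $L_n^{-1}\Lambda$.
\end{proposition}

\begin{proof}
We omit the index $n$. Partition $B_{11}$ into the Euclidean Voronoi cells of $X\cap B_{12}$. Adjacent cells have centers at distance at most $2.1/L$. Each cell has a bounded number of faces, each of area at most $CL^{1-d}$. Put $e'(x)=e(x)+L^{-2}$, so that $\sum e'(x)=o(L^{d-1})$.

With $\varepsilon$ as the unit of length, the first derivatives of the metric are $O(L^{-2})$. By the definition of $e(x)$, there is therefore an orthogonal matrix $O_x$ such that the map
$$
y\mapsto LO_x\gamma(x)^{1/2}(y-x)
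$$
matches points of $X$ with $\Lambda\cap\overline B_5$ up to an error $O(e'(x))$. Let $\Aut(\Lambda)$ be the finite group of orthogonal symmetries of $\Lambda$. As in the derivation of \eqref{eq:chain}, adjacent cells satisfy
\begin{equation}\label{eq:frames}
\dist\bigl(O_y,\Aut(\Lambda)O_x\bigr)=O\bigl(e'(x)+e'(y)\bigr).
\end{equation}

Consider the piecewise constant map that sends the cell of $x$ to the coset $\Aut(\Lambda)O_x$. By \eqref{eq:frames}, its jumps have total mass $o(1)$. Summing the jumps along segments shows that the mean distance between its values at two points of $B_{11}$ is $o(1)$. Hence a subsequence converges in $L^1$ to a constant coset. After a fixed orthogonal change of coordinates, we may assume that $u=\dist(O_x,\Aut(\Lambda))$ tends to zero in $L^1$.

Fix $\tau>0$ such that distinct elements of $\Aut(\Lambda)$ have distance greater than $10\tau$. By the coarea formula, there is $t\in(\tau,2\tau)$ for which the interface between $\{u<t\}$ and $\{u\geq t\}$ has area $o(1)$. The second set has volume $o(1)$, and on it we put $\varphi(y)=Ly$ modulo $\Lambda$. On a cell with $u<t$, we choose $O_x$ in its coset with $|O_x-I|<2\tau$ and put
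$$
\varphi(y)=LA_x(y-x)\pmod\Lambda,\qquad A_x=O_x\gamma(x)^{1/2}.
$$
For two adjacent cells of this kind, \eqref{eq:frames} gives $A_x-A_y=O(e'(x)+e'(y))$. Moreover, $LA_x(y-x)$ is within $O(e'(x))$ of $\Lambda$. Hence the jump of $\varphi$ is also $O(e'(x)+e'(y))$. Finally, $L(A_xA_x^T-I)=O_x\,L(\gamma(x)-I)\,O_x^T$. Thus the maps $\varphi$ form a $q_R$-admissible sequence.

Proposition~\ref{prop:rigidity} gives $R=0$ and $\varphi(y)-LOy-p\to0$ in measure on $B_{1/2}$. On each cell with $u<t$, this difference is $3L$-Lipschitz. The cell contains $B(x,1/(3L))$, and $\varphi(x)=0$. Hence $LOx+p$ is within $o(1)$ of $\Lambda$ for all but $o(L^d)$ points $x\in X\cap B_{1/2}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Proposition~\ref{prop:upper}. For the lower bound, put $\ell(z)=(\varepsilon/|\Rm(z)|)^{1/3}$. We claim that there is $\eta=\eta(d)>0$ with the following property. For every $M$, every $\kappa>0$ and all sufficiently small $\varepsilon$, each saturated $\varepsilon$-packing $X$ satisfies
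\begin{equation}\label{eq:ball}
\sum_{x\in X\cap B(z,12\ell(z))}e(x)\geq\eta\,\bigl(\ell(z)/\varepsilon\bigr)^{d-1}\qquad\text{whenever }|\Rm(z)|\geq\kappa.
\end{equation}
Otherwise, for each $n$ there are $M_n$ and $\kappa_n$ for which \eqref{eq:ball} fails with $\eta=1/n$ for arbitrarily small $\varepsilon$. With $\ell=\ell(z)$ and $L=\ell/\varepsilon$, the rescaled metric satisfies
$$
L(\gamma-I)=q_{\Rm(z)/|\Rm(z)|}+O(\ell/\kappa_n)\quad\text{in }C^1(B_{20}).
$$
Choosing $\varepsilon_n$ small enough, we obtain \eqref{eq:chart} along a subsequence, with $|R|=1$. This contradicts Proposition~\ref{prop:local}.

The right-hand side of \eqref{eq:ball} equals $\eta\,\varepsilon^{2/3-d}|\Rm(z)|^{1/3}\ell(z)^d$. By the Vitali covering lemma, there are disjoint balls as in \eqref{eq:ball} whose fivefold enlargements cover $\{|\Rm|\geq\kappa\}$. Summing over them gives
$$
\sum_{x\in X}e(x)\geq c\,\varepsilon^{2/3-d}\int_{\{|\Rm|\geq\kappa\}}|\Rm|^{1/3}.
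$$
Now take $X$ of maximal size and apply Proposition~\ref{prop:stability}. Since $\varepsilon^{1-d}=o(\varepsilon^{2/3-d})$, the lower bound follows by letting $\varepsilon\downarrow0$ and then $\kappa\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grains}]
Extend $X_\varepsilon$ to a saturated packing $X$. By Proposition~\ref{prop:stability}, both $\#(X\setminus X_\varepsilon)$ and $\sum_{x\in X}e(x)$ are $O(\varepsilon^{2/3-d})$. Put $\ell=2r$ and $L=\ell/\varepsilon$. The parts of these two quantities that lie in $B(z,12\ell)$ have mean $O(\varepsilon^{2/3}L^d)=o(L^{d-1})$ over $z\in M$. By Markov's inequality, they are uniformly $o(L^{d-1})$ for $z$ outside a set of volume $o(1)$.

Moreover, $L(\gamma-I)=O(\ell^3/\varepsilon)\to0$ in $C^1(B_{20})$. Thus \eqref{eq:chart} holds along every sequence of such points $z$. By saturation, $B(z,r)$ contains at least $cL^d$ points of $X$, and all but $o(L^d)$ of them belong to $X_\varepsilon$. A sequence of points $z$ for which the conclusion fails would therefore contradict Proposition~\ref{prop:local}.
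\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tammes} and Corollary~\ref{cor:riesz}]
Let $\varepsilon_N=2\arcsin(d_N/2)$, which tends to zero. An $\varepsilon$-packing of $\Sph$ with $N$ points exists for $\varepsilon=\varepsilon_N$, but not for $\varepsilon>\varepsilon_N$. Hence Theorem~\ref{thm:main} gives, for large $N$,
$$
c\,\varepsilon_N^{-4/3}\leq\frac{8\pi}{\sqrt3\,\varepsilon_N^2}-N\leq C\varepsilon_N^{-4/3}.
$$
It follows that $1-\varepsilon_N/\lambda_N$ is comparable to $N^{-1/3}$. Since $d_N=\varepsilon_N+O(N^{-3/2})$, the theorem is proved.

If a minimizer of the $s$-energy has minimal distance $t$, then
$$
d_N^{-s}\leq t^{-s}\leq\mathcal E_s(N)\leq N^2d_N^{-s}.
$$
Thus $t\geq N^{-2/s}d_N$, and the logarithm of the ratio in the corollary is $s\log(\lambda_N/d_N)+O(\log N)$. Both claims follow if $C_1$ is large.
\end{proof}

\section{A counterexample for five points}\label{sec:five}

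The optimal packing of five points on $\Sph$ is not unique. The steep term of the potential in Theorem~\ref{thm:five} keeps the points close to an optimal packing, and the other term penalizes the square pyramid. Together they favor a shape between the pyramid and the bipyramid.

\begin{proof}[Proof of Theorem~\ref{thm:five}]
The function $v$ is completely monotonic on $(0,\infty)$. A pair of points with inner product $t$ contributes
$$
\phi(t)=\exp(30t)+\exp(10^6t)
$$
to the energy. The triangular bipyramid has six orthogonal pairs, so its energy exceeds $6\phi(0)=12$.

Consider a square pyramid with its apex at the north pole and its base at height $-h$, where $-1<h<1$. It has four inner products equal to $-h$ and four equal to $h^2$. Its energy is therefore at least
$$
4\exp(-30h)+4+4\exp(10^6h^2).
$$
For $h\geq10^{-3}$ this is at least $4+4\exp(1)>14$. For $h<10^{-3}$ it is at least $4\exp(-0.03)+8>11.8$.

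Now put $a=2\cdot10^{-6}$ and $b=1/10$, and let $Y$ consist of the five points
$$
(0,0,1),\qquad\bigl(\pm\sqrt{1-a^2},0,-a\bigr),\qquad\bigl(0,\pm\sqrt{1-b^2},-b\bigr).
$$
Then
$$
E_v(Y)=2\phi(-a)+2\phi(-b)+4\phi(ab)+\phi(2a^2-1)+\phi(2b^2-1).
$$
We have $\phi(-a)<1+\exp(-2)<1.14$, $\phi(-b)<0.05$ and $\phi(ab)=\exp(6\cdot10^{-6})+\exp(0.2)<2.23$. The last two terms sum to less than $0.01$. Hence
$$
E_v(Y)<2.28+0.1+8.92+0.01<11.8,
$$
which proves the theorem.
\end{proof}

\end{document}
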